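\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\Gc}{\mathring G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\bD}{\mathbf D}
\newcommand{\eTh}{\eta_{\mathrm{Th}}}
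\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\title[Linear statistics for arbitrary variance profiles]{On fluctuations of mesoscopic linear statistics of Gaussian matrices with arbitrary variance profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be an $N\times N$ real symmetric or complex Hermitian Gaussian matrix with a doubly stochastic variance profile $S$. We assume no lower bound on the variances and no underlying geometry. We prove a Gaussian approximation for the mesoscopic linear eigenvalue statistics in the bulk, with a variance given explicitly by the traces $\Tr S^k$. It holds on every scale $\eta$ such that the Markov chain $S$, killed at rate $\eta$, makes at most $N^{-c}$ expected visits to any site after time zero. For random band matrices in dimensions $d\le3$ this gives the Altshuler--Shklovskii variance formula and its crossover to the Wigner--Dyson variance at the Thouless energy. In every dimension $d\ge2$, the resulting central limit theorem holds for all band widths $W\ge N^c$ and down to $\eta=N^{-1+c}$.
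\end{abstract}

\maketitle

\section{Introduction}

\subsection{Linear eigenvalue statistics of mean-field matrices}
Let $H$ be an $N\times N$ Hermitian random matrix with independent centered entries on and above the diagonal, and let $S=(s_{xy})$ be its variance profile. If the $s_{xy}$ are small and each row of $S$ sums to one, the eigenvalues follow the semicircle law on $[-2,2]$. The fluctuations around this law, near an energy $E$ and on a scale $\eta$, are measured by
\begin{equation}\label{stat}
\Tr f(H)-\E\Tr f(H),\qquad f(x)=\varphi\Big(\frac{x-E}{\eta}\Big).
\end{equation}

For Wigner matrices, He and Knowles \cite{HK} proved a central limit theorem (CLT) for \eqref{stat} on all mesoscopic scales $N^{-1}\ll\eta\ll1$. Li and Xu \cite{LX} treated doubly stochastic profiles that are \emph{flat}, meaning that all $s_{xy}$ are comparable to $N^{-1}$, and expressed the variance through $S$. The mesoscopic CLT has since been extended to Wigner-type matrices \cite{LLS,Ri} and to correlated matrices \cite{EL}. In all these mean-field models the mesoscopic variance in the bulk has the same limit as for the GOE or the GUE.

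\subsection{General variance profiles}
Without flatness the picture is different. The basic example is a band matrix of width $W$ on a $d$-dimensional torus of side $L$, which models a disordered conductor. Altshuler and Shklovskii \cite{AS} predicted that, for $d\le3$, the variance of \eqref{stat} is that of the GOE or GUE only below the Thouless energy $\eTh=W^2/L^2$, and grows like $(\eta/\eTh)^{d/2}$ above it. Argaman, Imry and Smilansky \cite{AIS} explained both regimes by a semiclassical relation between spectral correlations and the return probability of the classical diffusion.

Erd\H os and Knowles \cite{EK1,EK2} proved the Altshuler--Shklovskii formulas for $\eta\gg W^{-d/3}$. Their results allow non-Gaussian entries and include correlations at well separated energies. If $W$ is a small power of $L$, however, this range stops far above the Thouless energy. Local laws and delocalization for band matrices are now known down to the optimal scale, by work of Yau and Yin \cite{YY} and Erd\H os and Riabov \cite{ER} for $d=1$, and of Dubova, Yang, Yau and Yin \cite{D2,D3} and Lai and Yang \cite{LY} for $d\ge2$; see \cite{FYY} for power-law profiles.

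In this paper we remove the flatness assumption for Gaussian entries. Theorem \ref{main} states that \eqref{stat} is approximately Gaussian, with the variance found by Li and Xu, for every doubly stochastic $S$ and on every scale on which the Green function of the Markov chain $S$ is polynomially small. Theorem \ref{band} specializes this to band matrices. In particular, it gives the Altshuler--Shklovskii variance in three dimensions for all $W\ge N^c$, down to and across the Thouless energy.

The main difficulty arises when the chain is transient. For $d=3$ and $\eta\ge\eTh$, estimates based on the local law produce errors in the variance of size $N\eta W^{-C}$, whereas the variance itself is of order $N\eta^{3/2}W^{-3}$. One therefore has to gain a power of $\eta$, and no fixed power of $W^{-1}$ can replace it. We work along the characteristic flow of \cite{vSW,YY}. The loss comes from the drift of the resolvent $G$. This drift involves only $G$ and not $G^*$, and we use this to write it, to arbitrary precision, as a Gaussian divergence plus a harmless term (Lemma \ref{reduction}). In expectation the drift then acts as a small relative change of the noise. With an argument of Nash type, this yields a sharp bound on $\sum_{y\ne x}|G_{xy}|^4$, which controls all error terms at their true size (Lemma \ref{twopoint}). The iterated integration by parts behind Lemma \ref{reduction} is related to the light-weight expansions of \cite{YYY,D3}.

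The theorems are proved in Section \ref{sec:proof}, and the two lemmas in Sections \ref{sec:red} and \ref{sec:two}. We also need a local law. The versions cited above rely on the lattice, so we prove one for general $S$ in Section \ref{sec:ll}. There the subtraction of the Ward identity is akin to the regularizations in \cite{YY,ER,D3,LY}. The idea of closing the flow with operator and Hilbert--Schmidt norms of resolvent blocks appears in \cite{LY}.

\smallskip
{\it Notation:} We use stochastic domination in the sense of \cite{EKY}.
\begin{definition}
We write $X\prec X'$ or $X=O_\prec(X')$ if $\mathbb P(|X|>N^\epsilon X')\le N^{-D}$ for all $\epsilon,D>0$ and $N\ge N_0(\epsilon,D)$, uniformly in all parameters.
\end{definition}
Whenever we use such a bound inside an expectation, the random variable is deterministically bounded by $N^C$, so the exceptional event is negligible. We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$. Constants may depend on $\kappa$, $c_0$ and $\varphi$ below.

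For a matrix, $\|M\|$ is the operator norm, $\|M\|_2$ the Hilbert--Schmidt norm, and
\[
\|M\|_{\sup}:=\max_{x,y}|M_{xy}|,\qquad \|M\|_\infty:=\max_x\sum_y|M_{xy}|,\qquad \|M\|_S^2:=\sum_{x,y}s_{xy}|M_{xy}|^2 .
\]
For a vector, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the usual norms. A vector inside a matrix product stands for the corresponding diagonal matrix, and $\diag M$ is the vector of diagonal entries of $M$. We write $e_x$ for the basis vectors, $e_{xy}$ for the matrix units and $\circ$ for the entrywise product. The $a$-th row of $S$ is $s_a$, and $P_a$ is the diagonal matrix with diagonal $s_a$.

\section{Main results}

\begin{assumption}\label{ass}
The matrix $S=(s_{xy})_{x,y=1}^N$ is symmetric with nonnegative entries, and $\sum_ys_{xy}=1$ for all $x$. The matrix $H$ is centered Gaussian, real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), with
\[
\E H_{xy}H_{pq}=s_{xy}(\delta_{xq}\delta_{yp}+\gamma\,\delta_{xp}\delta_{yq}),\qquad \gamma:=2/\beta-1 .
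\]
\end{assumption}

For $\eta\in(0,1]$ set
\begin{equation}\label{B}
\Theta_\eta:=\big(1-(1-\eta)S\big)^{-1},\qquad B_j(\eta):=\|S\Theta_\eta^j\|_{\sup}=\max_{x,y}\sum_{k\ge1}k^{j-1}(1-\eta)^{k-1}(S^k)_{xy}\quad(j=1,2).
\end{equation}
Thus $B_1(\eta)$ measures the expected number of visits of the chain $S$ to a given site during the times $1\le k\lesssim1/\eta$. We consider energies in
\[
I_\kappa:=\{E:\ |E|\le2-\kappa,\ E^2+\delta_-\ge\kappa\},\qquad \delta_-:=1+\min\Spec S .
\]
The second condition only removes a neighborhood of $0$ when $S$ is nearly bipartite. For $f$ as in \eqref{stat} define
\begin{equation}\label{V}
V(f):=\frac1{2\beta}\sum_{k\ge1}k\,c_k(f)^2\,\Tr S^k,\qquad c_k(f):=\frac2\pi\int_0^\pi f(2\cos\theta)\cos(k\theta)\,\dd\theta,\qquad \cV:=N\eta^2B_2(\eta).
\end{equation}

\begin{theorem}\label{main}
Fix $\kappa,c_0>0$ and a real function $\varphi\in C_c^\infty(\R)$. There is $c_1>0$ such that the following holds for large $N$. Let $H$ satisfy Assumption \ref{ass}, let $E\in I_\kappa$, and let $\eta\le1/\log N$ satisfy
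\begin{equation}\label{cond}
B_1(\eta)\le N^{-c_0}.
\end{equation}
Then, for every $\omega\in C^2(\R)$ with bounded second derivative,
\begin{equation}\label{mainest}
\Big|\E\,\omega\big(\Tr f(H)-\E\Tr f(H)\big)-\E\,\omega\big(\sqrt{V(f)}\,\mathcal Z\big)\Big|\le N^{-c_1}\,\cV\,\sup|\omega''|,
\end{equation}
where $\mathcal Z$ is a standard Gaussian variable. In particular $|\Var\Tr f(H)-V(f)|\le2N^{-c_1}\cV$. If $V(f)\ge N^{-c_1/2}\cV$, then
\begin{equation}\label{clt}
\frac{\Var \Tr f(H)}{V(f)}\to1,\qquad\frac{\Tr f(H)-\E\Tr f(H)}{\sqrt{V(f)}}\xrightarrow{d}\mathcal N(0,1).
\end{equation}
\end{theorem}

\begin{remark}
(i) The quantity $\cV$ is the natural size of the variance. By \eqref{Bprop} and \eqref{ck} below, $V(f)\lesssim\cV$ always. Conversely, suppose that $S$ is positive semidefinite and $(S^k)_{xx}\lesssim N^{-1}\Tr S^k$ for all $x,k$, as for a vertex-transitive profile. Then \eqref{ck} and the monotonicity of $\Tr S^k$ give $V(f)\sim\cV$ for fixed $E\ne0$ and $\int\varphi\ne0$.

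(ii) For flat $S$ we have $B_1(\eta)\sim(N\eta)^{-1}$ and $\cV\sim1$. Formula \eqref{V} is then the series form of the variance in \cite{LX}, with vanishing fourth cumulants and with our normalization of the diagonal entries.

(iii) Some smallness of $B_1$ is necessary. If $H$ consists of independent GUE blocks of size $M$, then $B_1(\eta)=(M\eta)^{-1}$ and $V(f)\sim\cV=N/M$. For $M\eta\to0$ the true variance is $O(N\eta)=o(V(f))$.

(iv) Unlike \cite{LX}, we do not treat non-Gaussian entries, the spectral edges, or the expansion of the mean.
\end{remark}

We now apply the theorem to band matrices. Let $p$ be an even, compactly supported, Riemann integrable probability density on $\R^d$, and put $\mathsf D:=\frac12\int xx^Tp(x)\,\dd x$. Index the matrix by the torus $(\Z/L\Z)^d$, so that $N=L^d$, and let $s_{xy}$ be proportional to $p((x-y)/W)$. Set
\[
\eTh:=\frac{W^2}{L^2},\qquad \varrho:=\sqrt{4-E^2},\qquad \hat\varphi(r):=\int\varphi(x)e^{-\ii rx}\dd x,\qquad \mathsf P(s):=\sum_{n\in\Z^d}e^{-4\pi^2s\la n,\mathsf Dn\ra}.
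\]

\begin{theorem}[Altshuler--Shklovskii formula on all mesoscopic scales]\label{band}
Fix $d\ge1$, $c>0$, $E\in(-2,2)$ and a real nonzero $\varphi\in C_c^\infty(\R)$. Assume $N^c\le W=o(L)$ and $N^{-1+c}\le\eta\le1/\log N$. If $d=1$, assume also $\eta\ge N^cW^{-2}$. If $d\ge4$, assume $\int\varphi\ne0$. Then \eqref{clt} holds. For $d\le3$,
\begin{equation}\label{cross}
V(f)=\frac{1+o(1)}{\beta\pi^2}\int_0^\infty r\,|\hat\varphi(r)|^2\,\mathsf P\Big(\frac{\varrho\,\eTh}{\eta}\,r\Big)\dd r .
\end{equation}
For $d=4$ we have $V(f)\sim1+\eTh^{-2}\eta^2\log(1/\eta)$, and for $d\ge5$ we have $V(f)\sim1+\eTh^{-d/2}\eta^2$.
\end{theorem}

\begin{remark}
If $\eta/\eTh\to0$, then $\mathsf P$ may be replaced by $1$ in \eqref{cross}, which gives the GOE or GUE variance. If $\eta/\eTh\to\infty$, Poisson summation gives the Altshuler--Shklovskii law
\[
V(f)=\frac{1+o(1)}{\beta\pi^2\sqrt{\det\mathsf D}}\Big(\frac{\eta}{4\pi\varrho\,\eTh}\Big)^{d/2}\int_0^\infty r^{1-d/2}|\hat\varphi(r)|^2\dd r .
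\]
For $d=1$, the scale $W^{-2}$ is the level spacing within one localization length.
\end{remark}

\section{Preliminaries}

\subsection{Properties of the variance matrix $S$}
The entries of $\Theta_\eta$ are nonnegative and its rows sum to $1/\eta$. For $\eta'\le\eta$ we have $\Theta_{\eta'}=\Theta_\eta(1+(\eta-\eta')S\Theta_{\eta'})$. Hence
\begin{equation}\label{Bprop}
\|S\|_{\sup}\le B_1(\eta)\le B_2(\eta),\qquad \frac1{N\eta^j}\le B_j(\eta)\le B_j(\eta')\le\Big(\frac\eta{\eta'}\Big)^jB_j(\eta).
\end{equation}
From now on we assume \eqref{cond}. We fix a small $\tau\in(0,c_0/2)$, to be chosen in Section \ref{sec:proof}, and put
\[
\eta_*:=N^{-\tau}\eta,\qquad B:=B_1(\eta_*),\qquad Y:=B_2(\eta_*).
\]
Then $B\le N^{-c_0/2}$, $\eta_*\ge N^{-1}$ and $B\le Y$. For $\eta_*\le\zeta\le1$ and $k\ge1$, the entries of $S^k\Theta_\zeta$ are at most $B$, and those of $S^k\Theta_\zeta^2$ are at most $Y$. Since $\Theta_\zeta=1+(1-\zeta)S+(1-\zeta)^2S^2\Theta_\zeta$, we have, as quadratic forms,
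\begin{equation}\label{nash}
\Theta_\zeta\le2+S^2\Theta_\zeta\le2+\frac1{\zeta\log N}+\zeta\log N\cdot S^4\Theta_\zeta^2 .
\end{equation}

\subsection{The resolvent flow}
Let $H_t$ be the matrix Brownian motion such that $H_1$ has the law of $H$. Call $m\in\C$ \emph{admissible} if $\frac12\le|m|\le2$ and $2\Re m/|m|\in I_{\kappa/2}$. Define
\[
\zeta:=1-t|m|^2,\qquad \bD:=\{(t,m):\ t\ge0,\ m\text{ admissible},\ \zeta\ge\eta_*\},
\]
\[
z_t(m):=-\frac1m-tm,\qquad G=G_t(m):=(H_t-z_t(m))^{-1},\qquad \Gc:=G-m .
\]
Then $G_0(m)=m$, $G_t(\bar m)=G_t(m)^*$ and $|\Im z_t(m)|\sim\zeta$. Also $z_1(m_{sc}(z))=z$, where $m_{sc}$ is the Stieltjes transform of the semicircle law. The constants defining $\bD$ play no special role, and by \eqref{Bprop} halving $\eta_*$ changes $B$ and $Y$ by bounded factors. Every estimate that we prove on $\bD$ therefore also holds on a disc of radius $c\zeta$ around $m$. By Cauchy's formula, a derivative in $m$ then costs a factor $\zeta^{-1}$.

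Throughout, $\xi$ is an independent copy of $H$ and $\E_\xi$ is the expectation over it. We have
\[
\Sigma[M]:=\E_\xi\,\xi M\xi=\cS[M]+\gamma\,S\circ M^T,\qquad \E_\xi|\Tr\xi M|^2\le2\|M\|_S^2,
\]
where $\cS[M]$ is the diagonal matrix with diagonal $S\diag M$. By It\^o's formula,
\begin{equation}\label{ito}
\dd G=-G\,\dd H_t\,G+G\,\Xi\,G\,\dd t,\qquad \Xi:=\Sigma[G]-m .
\end{equation}
For two parameters $m_1,m_2$ we write $G_j=G_t(m_j)$. The two point function and its deterministic approximation are
\begin{equation}\label{T}
T_{xy}:=(G_1)_{xy}(G_2)_{yx},\qquad \Theta:=\frac{m_1m_2}{1-tm_1m_2S}.
\end{equation}
They agree at $t=0$, and $\partial_t\Theta=\Theta S\Theta$.

On $\bD$ we have $|1-tm^2\sigma|\gtrsim1$ for all $\sigma\in\Spec S$. The matrix $(1+tm^2S)/2$ therefore has operator norm at most $1-c$, and its $\|\cdot\|_\infty$ norm is at most $1$. Summing its powers and using $\|\cdot\|_\infty\le\sqrt N\|\cdot\|$ for the high ones, as in \cite{EKYY}, gives
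\begin{equation}\label{stab}
\|(1-tm^2S)^{-1}\|_\infty\lesssim\log N .
\end{equation}

We shall use the matrix Freedman inequality \cite{Tr,BGM} in the following form. If $\mathcal M$ is a continuous matrix martingale of size at most $N\times N$ with $\mathcal M_0=0$, and $v$ is deterministic, then
\begin{equation}\label{freedman}
\|\la\mathcal M,\mathcal M^*\ra_t\|+\|\la\mathcal M^*,\mathcal M\ra_t\|\prec v\quad\Longrightarrow\quad\sup_{s\le t}\|\mathcal M_s\|\prec\sqrt v .
\end{equation}

\subsection{Local law for the resolvent}
Set $\Lambda:=\max_{a,b}\|P_a^{1/2}GP_b^{1/2}\|$. The following theorem is proved in Section \ref{sec:ll}.

\begin{theorem}\label{locallaw}
Uniformly in $(t,m)\in\bD$, and with $(m_1,m_2)=(m,\bar m)$ in \eqref{T},
\begin{equation}\label{ll}
\|\Gc\|_{\sup}\prec\sqrt B,\qquad\Lambda\prec B,\qquad\|T-\Theta\|\prec\frac{\sqrt B}\zeta,\qquad T_{xy}\prec(ST)_{xy}\quad(x\ne y).
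\end{equation}
\end{theorem}

The next lemma is used both inside the proof of Theorem \ref{locallaw} and, once that theorem is known, with $\vartheta=\sqrt B$ and $\prec$ in place of $\lesssim$.

\begin{lemma}\label{basic}
Let $\sqrt B\le\vartheta\le1$, and suppose that $\|\Gc\|_{\sup}\le\vartheta$ and $\Lambda\le\vartheta^2$. Then
\begin{equation}\label{b1}
\|G\|+\|Ge_x\|_2^2+\|GP_a^{1/2}\|_2^2\lesssim\frac1\zeta,\qquad\|GP_a^{1/2}\|^2\lesssim\frac{\vartheta^2}\zeta,\qquad\sum_ps_{ap}|G_{xp}|^2\lesssim\vartheta^2,\qquad\|\Xi\|\lesssim\vartheta,
\end{equation}
and, for every matrix $M$,
\begin{equation}\label{b2}
\|\diag(MG)\|_2\lesssim\frac{\|M\|_2}{\sqrt\zeta},\qquad\|MG\|_S\lesssim\frac{\vartheta\|M\|_2}{\sqrt\zeta},\qquad\|G(S\circ M)\|_2\lesssim\frac{\vartheta\|M\|_S}{\sqrt\zeta}.
\end{equation}
The same bounds hold for $G^*$ and $G^T$. Suppose that $G_1$ and $G_2$ both satisfy the hypotheses, with comparable values of $\zeta$. Then $\|T\|\lesssim1/\zeta$. For a deterministic vector $w$ and $X:=G_1wG_2$, the vector $Tw=\diag X$ satisfies $\dd(Tw)=(TSTw+\mathfrak r)\dd t+\dd\mathcal M$, where $\mathcal M$ is a martingale and
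\begin{equation}\label{vec}
\|\mathfrak r\|_2\lesssim\frac{\vartheta\|X\|_2}{\sqrt\zeta}+\frac{\vartheta\|X\|_S}\zeta,\qquad \dd\la\mathcal M^*,\mathcal M\ra\lesssim\vartheta^2\|X\|_2^2\,\dd t .
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{b1} and the bound on $\|T\|$ follow from the Ward identity $G^*G=\Im G/\Im z_t$ and the Schur test. For \eqref{b2}, use Cauchy--Schwarz, the identity $\|MG\|_S^2=\sum_x\|e_x^TMGP_x^{1/2}\|_2^2$, and the fact that the $x$-th column of $S\circ M$ is $P_xMe_x$. By \eqref{ito},
\[
\dd X=-G_1\dd H_tX-X\dd H_tG_2+\big(G_1\Xi_1X+X\Xi_2G_2+G_1\Sigma[X]G_2\big)\dd t .
\]
Here $\diag(G_1\cS[X]G_2)=TSTw$, and the other drift terms are bounded by \eqref{b1} and \eqref{b2}. Finally,
$\sum_x\E_\xi|(G_1\xi X)_{xx}|^2\le2\sum_{x,p,q}s_{pq}|(G_1)_{xp}|^2|X_{qx}|^2\lesssim\vartheta^2\|X\|_2^2$, and likewise for $X\xi G_2$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{band}}\label{sec:proof}

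Let $\partial_{pq}$ be the derivative in the entry $(H_t)_{pq}$, normalized so that $\partial_{pq}G=-G(e_{pq}+\gamma e_{qp})G$. For a family $\Psi=(\Psi_{pq})$ of functions of $H_t$, its Gaussian divergence is
\[
\dv\Psi:=\sum_{p,q}\big((H_t)_{pq}\Psi_{pq}-ts_{pq}\partial_{qp}\Psi_{pq}\big).
\]
Gaussian integration by parts reads
\begin{equation}\label{ibp}
\E[F\dv\Psi]=t\sum_{p,q}s_{pq}\E[\Psi_{pq}\,\partial_{qp}F].
\end{equation}
It\^o's formula for $\ell_t(m):=\log\det(H_t-z_t(m))$ gives
\begin{equation}\label{logdet}
\dd\ell_t=\Tr(G\,\dd H_t)+\big(m\Tr G-\tfrac12\Tr G\Sigma[G]\big)\dd t=\Tr(G\,\dd H_t)+(\cO+\text{deterministic})\,\dd t,
\end{equation}
where
\[
\cO:=-\frac12\sum_{x,y}s_{xy}\big(\Gc_{xx}\Gc_{yy}+\gamma\,\Gc_{xy}^{\,2}\big)-\gamma m\sum_xs_{xx}\Gc_{xx}.
\]
The first lemma represents the drifts in \eqref{logdet} and \eqref{ito} by divergences.

\begin{lemma}\label{reduction}
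Fix $D>0$. Uniformly in $(t,m)\in\bD$ the following representations hold, with all terms analytic in $m$.
\begin{enumerate}
\item[(i)] $\cO=C_t(m)+\dv\Psi+O_\prec(N^{-D})$, where $C_t(m)$ is deterministic and
\[
\|\partial_m\Psi\|_S\prec\sqrt{NB}\,\big(\sqrt B+\|\partial_m\Gc\|_{\sup}\big).
\]
\item[(ii)] There is a random matrix $A$ with $\|A\|_\infty+\|A^T\|_\infty\prec\sqrt B$ such that, entry by entry,
\[
G\,\Xi\,G=GA-\dv\big((GAe_{pq}G)_{p,q}\big)+O_\prec(N^{-D}).
\]
\end{enumerate}
The entries of $\Psi$, $A$ and the remainders are polynomials of bounded degree in the entries of $G$, with coefficients bounded by $N^C$.
\end{lemma}

The second lemma contains the sharp estimates. We call $m_1,m_2$ \emph{close} at time $t$ if both $(t,m_j)$ lie in $\bD$, the two values of $\zeta$ are comparable, and
\[
\min(|m_1-m_2|,|m_1-\bar m_2|)\le C\eta+c_*\zeta ,
\]
where $c_*$ is a small constant. A close pair is also close at all earlier times.

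\begin{lemma}\label{twopoint}
Uniformly on $\bD$,
\begin{equation}\label{deriv}
\sum_{y\ne x}|G_{xy}|^4\prec Y,\qquad\|\partial_m\Gc\|_{\sup}\prec\sqrt{Y/\zeta}.
\end{equation}
Moreover, there are constants $\theta,C>0$, independent of $\tau$, such that for close pairs
\begin{equation}\label{Q}
\Big(\E\big|\partial_{m_1}\partial_{m_2}\Tr S(T-\Theta)\big|^2\Big)^{1/2}\prec N^{C\tau}B^\theta\,\frac{NY}\zeta .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tilde f(x+\ii y):=\sum_{j\le n}f^{(j)}(x)(\ii y)^j/j!$. Let $\mathcal C$ be the positively oriented boundary of the strip $|\Im z|\le C\eta_*$, with $C$ so large that $(1,m_{sc}(z))\in\bD$ for all $z\in\mathcal C$ with $\Re z\in\operatorname{supp}f$. Put
\[
f_1(\lambda):=\frac1{2\pi\ii}\int_{\mathcal C}\frac{\tilde f(z)}{z-\lambda}\dd z=\int\partial_m\log(\lambda-z_1(m))\,\mu(\dd m),
\]
where we substituted $m=m_{sc}(z)$. The function $f_1$ is real, and the complex measure $\mu$ has total variation $O(\eta)$. Since $|\bar\partial\tilde f|\lesssim|y|^n\eta^{-n-1}$, the Cauchy--Pompeiu formula gives $\|f-f_1\|_{C^1}\le N^{-D}$ if $n=n(\tau,D)$ is large. We may subtract a linear function from $\omega$, and $V(g)\lesssim N\|g\|_{C^1}^2$ for every $g$. It therefore suffices to prove \eqref{mainest} for $f_1$.

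Define the real process $X_t:=\int\partial_m\ell_t\,\dd\mu$ and the Hermitian matrix $\Phi_t:=\int\partial_mG\,\dd\mu$, which is the gradient of $X_t$ in $H_t$. Then $X_0$ is deterministic and $X_1=\Tr f_1(H_1)$. By \eqref{logdet}, the centered process $X_t^\circ:=X_t-\E X_t$ satisfies
\[
\dd X_t^\circ=\Tr(\Phi_t\dd H_t)+(R_t-\E R_t)\dd t,\qquad R_t:=\int\partial_m\cO\,\dd\mu .
\]
On the support of $\mu$ all pairs are close and $\zeta\sim1-t+\eta_*$.

The rate of the quadratic variation of $X^\circ$ is
\[
q_t=\frac2\beta\|\Phi_t\|_S^2=\frac2\beta\iint\partial_{m_1}\partial_{m_2}\Tr(ST)\,\mu(\dd m_1)\mu(\dd m_2).
\]
Let $v_t$ be the last expression with $\Theta$ in place of $T$. By \eqref{Q},
\begin{equation}\label{qv}
\E|q_t-v_t|\prec N^{C\tau}B^\theta\eta^2NY/\zeta .
\end{equation}
We have $\int_0^1\Tr S\Theta\,\dd t=\sum_{k\ge1}k^{-1}(m_1m_2)^k\Tr S^k$. Also
\[
\log(2\cos\alpha-z_1(m))=-\log m-2\sum_{k\ge1}k^{-1}(-m)^k\cos k\alpha ,
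\]
so that $c_k(f_1)=-2(-1)^k\int m^{k-1}\dd\mu$. Hence $\int_0^1v_t\,\dd t=V(f_1)$.

Let $\omega_t$ be the convolution of $\omega$ with the centered Gaussian law of variance $\int_t^1\E q_s\,\dd s$. By It\^o's formula,
\begin{equation}\label{heat}
\frac{\dd}{\dd t}\E\,\omega_t(X_t^\circ)=\frac12\E\big[\omega_t''(X_t^\circ)(q_t-\E q_t)\big]+\E\big[\omega_t'(X_t^\circ)(R_t-\E R_t)\big].
\end{equation}
The first term is controlled by \eqref{qv}. By Lemma \ref{reduction}(i), $R_t-\E R_t$ equals $\dv\int\partial_m\Psi\,\dd\mu$ up to a negligible error. By \eqref{deriv} and $\Tr S\le NB$,
\[
\|\Phi_t\|_S\prec\eta\sqrt{NY/\zeta},\qquad\Big\|\int\partial_m\Psi\,\dd\mu\Big\|_S\prec\eta\sqrt{BNY/\zeta}.
\]
Thus \eqref{ibp} bounds the second term in \eqref{heat} by $O_\prec(\sqrt B\,\eta^2NY/\zeta)\sup|\omega''|$.

We integrate \eqref{heat} over $[0,1]$, using $\int_0^1\dd t/\zeta\lesssim\log N$. By \eqref{qv} we may then replace the variance $\int_0^1\E q_t\,\dd t$ in $\omega_0(0)$ by $V(f_1)$. The total error is $O_\prec(N^{C\tau}B^{\min(\theta,1/2)}\eta^2NY)\sup|\omega''|$. Since $B\le N^{-c_0/2}$ and $\eta^2NY\le N^{2\tau}\cV$, a small choice of $\tau$ proves \eqref{mainest}. The remaining statements follow with $\omega(x)=x^2$ and $\omega(x)=\exp(\ii\lambda x/\sqrt{V(f)})$.
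\end{proof}

\begin{proof}[Proof of Theorem \ref{band}]
Write $E=2\cos\theta_0$. A change of variables and integration by parts give, for every fixed $n$,
\begin{equation}\label{ck}
c_k(f)=\frac{2\eta}{\pi\varrho}\Big(\Re\big[e^{\ii k\theta_0}\hat\varphi(k\eta/\varrho)\big]+O(\eta)\Big),\qquad|c_k(f)|\lesssim\eta(1+k\eta)^{-n}.
\end{equation}

The eigenvalues of $S$ are $\sigma(q)=\sum_xs_{0x}e^{\ii q\cdot x}$, where $q\in\frac{2\pi}L\Z^d\cap(-\pi,\pi]^d$. Since $p$ is bounded below on some cube, $|\sigma(q)|\le1-c\min(1,W^2|q|^2)$, and $\delta_-\gtrsim1$. Moreover, $1-\sigma(q)=(1+o(1))W^2\la q,\mathsf Dq\ra$ as $W|q|\to0$, and $\sum_q\sigma(q)^2\lesssim N/W^d=\eTh^{-d/2}$. For $k\ge2$, the modes with $W|q|\ge1$ contribute $O(e^{-ck}\eTh^{-d/2})$ to $\sum_q|\sigma(q)|^k$. As $\mathsf P(s)\sim1+s^{-d/2}$, we obtain
\begin{equation}\label{llt}
N\|S^k\|_{\sup}\lesssim\mathsf P(k\eTh)\quad(k\ge1),\qquad\Tr S^k=(1+o(1))\mathsf P(k\eTh)\quad(k,N\to\infty).
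\end{equation}
The first bound gives $B_1(\eta)\lesssim(N\eta)^{-1}+W^{-1}\eta^{-1/2}$ for $d=1$, and $B_1(\eta)\lesssim(N\eta)^{-1}+W^{-d}\log N$ for $d\ge2$. So \eqref{cond} holds. It also gives
\[
V(f)\lesssim\cV\lesssim\cV_d:=1+\eTh^{-d/2}\eta^2\sum_{k\le1/\eta}k^{1-d/2}.
\]
It remains to prove $V(f)\gtrsim\cV_d$ and \eqref{cross}.

Let $d\le3$. By \eqref{ck} and \eqref{llt}, the series \eqref{V} divided by $\cV_d$ is a Riemann sum in $r=k\eta/\varrho$. It is dominated by the integrable function $C(r+r^{1-d/2})(1+r)^{-n}$. We have $2(\Re[e^{\ii k\theta_0}\hat\varphi])^2=|\hat\varphi|^2+\Re[e^{2\ii k\theta_0}\hat\varphi^2]$, and the oscillating part contributes $o(1)$ because $e^{2\ii\theta_0}\ne1$. This proves \eqref{cross}, and hence $V(f)\sim\cV_d$.

For $d\ge4$, keep only the terms $k_0\le k\le c'/\eta$ in \eqref{V}, with $k_0$ large and $c'$ small. For these terms $\Tr S^k\gtrsim\mathsf P(k\eTh)$, and $c_k(f)^2+c_{k+1}(f)^2\gtrsim\eta^2$ because $\hat\varphi(0)\ne0$. Again $V(f)\gtrsim\cV_d$.
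\end{proof}

\section{Proof of Lemma \ref{reduction}}\label{sec:red}

By the definition of $z_t$, we have $G=m-m(H_t+tm)G$. Let $\cP$ be a polynomial in the entries of $G$. Multiplying the $(x,y)$ entry by $\cP$ and using the definition of $\dv$, we obtain the exact identity
\begin{equation}\label{master}
G_{xy}\cP=m\delta_{xy}\cP-m\dv\big((\delta_{px}G_{qy}\cP)_{p,q}\big)+tm\sum_qs_{xq}\Big(\Gc_{qq}G_{xy}\cP+\gamma G_{qx}G_{qy}\cP-G_{qy}\partial_{qx}\cP\Big).
\end{equation}
The derivative acts by $-\partial_{qx}G_{ab}=G_{aq}G_{xb}+\gamma G_{ax}G_{qb}$.

We iterate \eqref{master} on two classes of expressions. Given a deterministic tensor $c$, the \emph{closed} and the \emph{open} monomial of degree $k$ are, respectively,
\[
\cO(c)=\sum_{\mathbf x}c(x_1,\dots,x_{2k})\prod_{j=1}^k\Gc_{x_{2j-1}x_{2j}},\qquad
\cO(c)_{uv}=\sum_{\mathbf x}c(x_1,\dots,x_{2k+2})\,G_{x_1v}G_{ux_2}\prod_{j=2}^{k+1}\Gc_{x_{2j-1}x_{2j}} .
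\]
A closed monomial of degree zero is a deterministic constant. An open monomial has the form $GA(c)G$. The \emph{weight} of a monomial is
\[
\mathsf w:=\|c\|B^{k/2},\qquad\text{where}\quad\|c\|:=\max_i\max_x\sum_{\mathbf x:\,x_i=x}|c(\mathbf x)| .
\]
By \eqref{ll}, a closed monomial of positive degree is $O_\prec(N\mathsf w)$, and $\|A(c)\|_\infty+\|A(c)^T\|_\infty\prec\mathsf w$. The quantity $\cO$ in \eqref{logdet} is a sum of closed monomials of weight $O(B)$. The matrix $G\Xi G$ is a sum of open monomials of weight $O(\sqrt B)$.

Apply \eqref{master} to the first factor of a monomial, with $x=x_1$ and with $\cP$ the product of the other factors. In the sum over $q$, write every new resolvent entry as $m\delta+\Gc$, except for the entries carrying the external indices $u,v$. Three kinds of terms result.
\begin{enumerate}
\item[(a)] No Kronecker delta appears. The degree increases by one. The norm of the coefficient is $O(\|c\|)$, because $S$ is doubly stochastic.
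\item[(b)] A delta identifies $q$ with one of the $x_i$. The sum over $q$ disappears, and $s_{xq}\le B$, so the new coefficient has norm $O(B\|c\|)$ unless the term is a constant. The degree drops by at most two for a closed monomial, and by at most one for an open monomial.
\item[(c)] The index $q$ remains free, and a delta identifies $x_1$ with some $x_j$. The term is then $\cO(R_jc)$, where
\[
(R_jc)(\mathbf x):=\delta_{x_1x_j}\sum_y(tm^2S)_{x_1y}\,c(\mathbf x)\big|_{x_1=x_j=y}.
\]
Each $j$ in a set $J$ occurs exactly once. This set consists of the even $j$ if $\beta=2$, and of all $j\ge2$ if $\beta=1$.
\end{enumerate}
Call a new monomial \emph{improved} if its weight is $O_\prec(\sqrt B\,\mathsf w)$, or if it is a constant, or if it is closed with smaller degree and weight $O_\prec(\mathsf w)$. All terms of kinds (a) and (b) are improved.

To remove the terms (c), we invert $1-R$ approximately, where $R:=\sum_{j\in J}R_j$. Let $U:=tm^2S(1-tm^2S)^{-1}$. By \eqref{stab},
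\begin{equation}\label{U}
\|U\|_\infty+\|\partial_mU\|_\infty\prec1,\qquad\|U\|_{\sup}+\|\partial_mU\|_{\sup}\prec B .
\end{equation}
Define $U_j$ like $R_j$, with $U$ in place of $tm^2S$, so that $U_j=R_j+R_jU_j$. The tensor $\tilde c:=c+\sum_{j\in J}U_jc$ then satisfies $\|\tilde c\|\prec\|c\|$ and
\[
(1-R)\tilde c=c-\sum_{i,j\in J,\ i\ne j}R_iU_jc .
\]
In $R_iU_jc$ with $i\ne j$, the kernel $U_{y'y}$ multiplies $c$ evaluated at $x_1=x_j=y$ and $x_i=y'$. Both indices of $U$ are thus arguments of $c$. Bounding $U$ by its largest entry gives $\|R_iU_jc\|\prec B\|c\|$, so these terms are improved as well.

Applying \eqref{master} to $\cO(\tilde c)$ therefore yields, for closed and open monomials respectively,
\begin{align*}
\cO(c)&=\dv\Psi(\tilde c)+\text{improved monomials},\qquad \Psi(\tilde c)_{pq}:=-m\sum_{\mathbf x:\,x_1=p}\tilde c(\mathbf x)\,G_{qx_2}\prod_{j=2}^k\Gc_{x_{2j-1}x_{2j}},\\
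\cO(c)&=mGA(\tilde c)-m\dv\big((GA(\tilde c)e_{pq}G)_{p,q}\big)+\text{improved monomials}.
\end{align*}
We repeat this on every nonconstant improved monomial. Since $B\le N^{-c_0/2}$, after a bounded number of steps only constants and monomials of negligible weight remain. This proves (ii), with $A$ the sum of the matrices $mA(\tilde c)$. It also proves the representation in (i), with $\Psi$ the sum of the $\Psi(\tilde c)$.

It remains to bound $\partial_m\Psi$. The estimates on the coefficients used only the absolute bounds on $S$ and $U$. By \eqref{U}, every closed monomial that occurs therefore satisfies $(\|\tilde c\|+\|\partial_m\tilde c\|)B^{k/2}\prec B$. Fix $p$ and take the $\ell^2$ norm in $q$ with weights $s_{pq}$. In this norm $G_{qx_2}$ is $O_\prec(\sqrt B)$, like each factor $\Gc$. A differentiated factor contributes at most $\sqrt B+\|\partial_m\Gc\|_{\sup}$ instead of $\sqrt B$. Hence
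\[
\Big(\sum_qs_{pq}|\partial_m\Psi_{pq}|^2\Big)^{1/2}\prec\sqrt B\big(\sqrt B+\|\partial_m\Gc\|_{\sup}\big).
\]
Summing the squares over $p$ completes the proof. \qed

\section{Proof of Lemma \ref{twopoint}}\label{sec:two}

Let $F$ be a polynomial of fixed degree in the entries of finitely many resolvents $G_t(m_i)$, with coefficients bounded by $N^C$. Complex conjugates are included, since $G_t(m)^*=G_t(\bar m)$. Write $G$ for the tuple of resolvents, and $DF$, $D^2F$ for the differentials with respect to their entries. Combining \eqref{ito}, Lemma \ref{reduction}(ii) and \eqref{ibp}, we get
\begin{equation}\label{gen}
\frac{\dd}{\dd t}\E F=\E\Big[\partial_tF+DF[GA]+\E_\xi D^2F\big[G(\tfrac12+tA)\xi G,\;G\xi G\big]\Big]+O(N^{-D}).
\end{equation}
By Cauchy's formula, \eqref{gen} also applies when $F$ depends on derivatives of $G$ in $m$. We omit the terms $O(N^{-D})$ below. The constants $\theta,C>0$ may change from line to line, and they do not depend on $\tau$.

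\subsection{The sharp bound on $Ts_a$}
In this subsection, suppose that a deterministic number $Y'\ge Y$ satisfies
\begin{equation}\label{hyp}
\|\mathsf Ts_a\|_2^2\prec Y'\quad\text{uniformly in $a$ and on $\bD$, where }\mathsf T_{xy}:=|G_{xy}|^2 .
\end{equation}
Replacing $m$ by $\bar m$ transposes $\mathsf T$. By the last bound in \eqref{ll}, every row and column of $\mathsf T$, with its diagonal entry removed, has squared norm $O_\prec(Y')$. Hence, for every vector $w$,
\begin{equation}\label{rows}
\|\mathsf Tw\|_2+\|\mathsf T^Tw\|_2\prec\|w\|_2+\sqrt{Y'}\,\|w\|_1 .
\end{equation}
Put $K_{xy}:=|A_{xy}|/\sqrt B$. The row and column sums of $K$ are $O_\prec(1)$, and by Cauchy--Schwarz
\begin{equation}\label{K}
|(MA)_{xy}|^2\prec B\sum_p|M_{xp}|^2K_{py}\qquad\text{for every matrix }M.
\end{equation}

We use the seminorm $\|M\|_+^2:=\|\diag M\|_2^2+\|M\|_S^2$.

\begin{lemma}\label{eff}
Assume \eqref{hyp}, let $m_1,m_2$ be close, and put $X:=G_1P_aG_2$. Then $\|X\|_+^2\prec Y'$. For every polynomial $F$ in $X$ and $X^*$,
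\[
\Big|\frac{\dd}{\dd t}\E F-\E\big[\partial_tF+DF[G_1\cS[X]G_2]\big]\Big|\prec\frac{\sqrt B}\zeta\,\E\Big[\sqrt{Y'}\,\|DF\|+Y'\,\|D^2F\|\Big].
\]
Here the differentials are the real differentials in $X$, and their norms refer to $\|\cdot\|_+$.
\end{lemma}

\begin{proof}
Call a matrix $M$ \emph{dominated} if $|M_{xy}|^2\prec g_xg'_y$ for nonnegative vectors with $\|g\|_2^2,\|g'\|_2^2\prec Y'$. A dominated matrix satisfies $\|M\|_+^2\prec Y'$. By Cauchy--Schwarz, $X$ is dominated, with $g=\mathsf T_1s_a$ and $g'=\mathsf T_2^Ts_a$. By \eqref{K} and \eqref{rows}, so are $B^{-1/2}XA_2$ and $B^{-1/2}G_1A_1P_aG_2$. We now estimate the terms of \eqref{gen}. The matrix $X^*$ has the same form as $X$, so it needs no separate treatment.

\emph{Terms containing $DF$.} Besides $G_1\cS[X]G_2$, the differential $DF$ is evaluated at
\[
G_1A_1P_aG_2,\qquad XA_2,\qquad\gamma\,G_1(S\circ X^T)G_2,\qquad tG_1A_1\Sigma[X]G_2,\qquad tG_1\Sigma[XA_2]G_2 .
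\]
We claim that each of these has seminorm $O_\prec(\sqrt{BY'}/\zeta)$. For the first two this follows from domination, and for the third from \eqref{b2}. For the last two, note that the squared $\ell^1$ norms of the columns of $\Sigma[M]$ add up to $O(\|M\|_+^2)$. Since $\|Gw\|_2\prec\zeta^{-1/2}\|w\|_1$, it follows that
\[
\|G_1A_1\Sigma[X]\|_2+\|G_1\Sigma[XA_2]\|_2\prec\sqrt{BY'/\zeta}.
\]
The claim now follows from $\|MG_2\|_+\prec\zeta^{-1/2}\|M\|_2$.

\emph{Terms containing $D^2F$.} By Cauchy--Schwarz it suffices to bound $\E_\xi\|\cdot\|_+^2$ by $O_\prec(\sqrt B\,Y'/\zeta)$ for each of
\[
G_1\xi X,\qquad X\xi G_2,\qquad G_1A_1\xi X,\qquad XA_2\xi G_2 .
\]
By \eqref{K} and $\|\mathsf T_1\|\prec1/\zeta$,
\[
\E_\xi\|G_1A_1\xi X\|_+^2\prec B\,\la g',(1+S)\mathsf T_1KSg\ra\prec BY'/\zeta ,
\]
and $XA_2\xi G_2$ is handled in the same way. For $G_1\xi X$, put $M:=(1+S)\mathsf T_1S$. By \eqref{hyp} and the sentences following it, all rows and columns of $M$ have squared norm $O_\prec(Y')$. The Schur test thus gives $\|M\circ M\|\prec Y'$. Also $\|X\|_2\le\|G_1P_a^{1/2}\|\,\|P_a^{1/2}G_2\|_2\prec\sqrt B/\zeta$. Therefore
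\[
\E_\xi\|G_1\xi X\|_+^2\le2\sum_{y,q}M_{yq}|X_{qy}|^2\prec\Big(\sum_{y,q}M_{yq}^2\,g_qg'_y\Big)^{1/2}\|X\|_2\prec\frac{\sqrt B\,Y'}\zeta .
\]
The term $X\xi G_2$ is symmetric to this one.
\end{proof}

Take $(m_1,m_2)=(m,\bar m)$ and $g:=\diag X=Ts_a$. The main drift of $g$ in Lemma \ref{eff} is $TSg$. We have $\|g\|_1\prec1/\zeta$ by \eqref{b1}, and $\Theta S\le4\Theta_\zeta$. By \eqref{ll} and \eqref{nash},
\[
\la g,TSg\ra\le C\Big(1+\frac1{\zeta\log N}\Big)\|g\|_2^2+O_\prec\Big(\frac{Y+\sqrt B\,Y'}\zeta\Big).
\]
Apply Lemma \ref{eff} to $F=\|g\|_2^{2n}$. By H\"older's inequality, $u:=(\E F)^{1/n}$ satisfies
\[
u'\le C\Big(1+\frac1{\zeta\log N}\Big)u+O_\prec\Big(\frac{Y+\sqrt B\,Y'}\zeta\Big),\qquad u(0)\lesssim B .
\]
Since $\int\dd t/\zeta\lesssim\log N$, Gronwall's inequality gives $u\prec Y+\sqrt B\,Y'$. As $n$ is arbitrary, \eqref{hyp} holds with $Y+\sqrt B\,Y'$ in place of $Y'$. By \eqref{b1} it holds with $Y'=N^2$. A bounded number of iterations therefore proves \eqref{hyp} with $Y'=Y$. This gives the first bound in \eqref{deriv}, and from now on $Y'=Y$.

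\subsection{The derivative of the resolvent}
Split $\mathsf T$ into its diagonal and off-diagonal parts. The entries of $S\mathsf T$ and $\mathsf TKS$ are $O_\prec(B)$, and the off-diagonal rows and columns of $\mathsf T$ have norm $O_\prec(\sqrt Y)$. Hence $(\mathsf TS\mathsf T)_{xy}+(\mathsf TKS\mathsf T)_{xy}\prec Y$, and so
\begin{equation}\label{noise}
\E_\xi|(G\xi G)_{xy}|^2\prec Y,\qquad\E_\xi|(GA\xi G)_{xy}|^2\prec BY .
\end{equation}
Apply \eqref{gen} to $|Z|^{2n}$, where $Z:=\partial_m\Gc_{xy}$ vanishes at $t=0$. By \eqref{noise}, the bound $\|GA\|_{\sup}\prec\sqrt B$ and Cauchy's formula,
\[
\frac{\dd}{\dd t}\E|Z|^{2n}\prec\frac{\sqrt B}\zeta\,\E|Z|^{2n-1}+\frac Y{\zeta^2}\,\E|Z|^{2n-2}.
\]
Integrating gives $(\E|Z|^{2n})^{1/n}\prec Y/\zeta$. This proves the second bound in \eqref{deriv}.

\subsection{The two point function for close pairs}
Let $\Upsilon:=T-\Theta$. We first show that, for close pairs,
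\begin{equation}\label{op2}
\|\Upsilon\|\prec N^{C\tau}B^\theta/\zeta .
\end{equation}
For a unit vector $w$, the matrix $X=G_1wG_2$ satisfies $\|X\|_2\prec\zeta^{-3/2}$ and $\|X\|_S\prec\sqrt B/\zeta$. Exchanging $m_1$ and $m_2$ transposes $T$, so \eqref{vec} controls both quadratic variations in \eqref{freedman}. Consequently, for $s\le t$,
\begin{equation}\label{duh}
\Upsilon_t=\Upsilon_s+\int_s^t(\Theta S\Upsilon+\Upsilon S\Theta+\Upsilon S\Upsilon)\,\dd r+O_\prec(\sqrt B/\zeta_t)
\end{equation}
in operator norm. Using dyadic values of $\zeta_t$, we see that this holds simultaneously for all $s\le t$.

If $m_1$ and $m_2$ lie in the same half-plane, then $\|\Theta\|\lesssim1$. Stop the process when $\zeta\|\Upsilon\|$ reaches $B^{1/4}$. Up to this time, \eqref{duh} and Gronwall's inequality give $\|\Upsilon\|\prec\sqrt B/\zeta$. So the threshold is not reached, and \eqref{op2} follows.

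Now let $m_1$ and $m_2$ lie in opposite half-planes. On a bidisc of radius $c\zeta$ about $(m_1,\bar m_1)$, the function $\zeta\Upsilon$ is analytic and $O_\prec(1)$. Parametrize the bidisc by $(m_1+a+\ii b,\ \bar m_1+a-\ii b)$ with $a,b\in\C$. For real $a,b$ we have $\zeta\|\Upsilon\|\prec\sqrt B$ by \eqref{ll}; a net argument makes these bounds simultaneous. Apply the two-constants theorem for a disc and its real diameter, first in $a$ and then in $b$. It gives $\zeta\|\Upsilon\|\prec B^\theta$ on a smaller bidisc. If $c_*$ is small, this proves \eqref{op2} as long as $\zeta\ge C'\eta$ with $C'$ large. Afterwards $\zeta$ decreases by a factor of at most $C'N^\tau$. The integrand in \eqref{duh} is at most $C\|\Upsilon\|/\zeta$ by Lemma \ref{basic}, so Gronwall's inequality costs a factor $N^{C\tau}$. This proves \eqref{op2}.

Next we show, with $X_a:=G_1P_aG_2$, that
\begin{equation}\label{HS}
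\E\|\Upsilon S\|_2^2\prec N^{C\tau}B^\theta NY,\qquad\E\|X_a\|_S^2\prec\sqrt B\,Y .
\end{equation}
For close pairs, $|\Theta|\lesssim\Theta_\zeta$ as functions of $S$. In particular $\|\Theta s_a\|_2^2\lesssim Y$. Apply Lemma \ref{eff} to $F=\|\Upsilon s_a\|_2^2=\|\diag X_a-\Theta s_a\|_2^2$. The main term is
\[
2\Re\la\Upsilon s_a,\ \Upsilon STs_a+\Theta S\Upsilon s_a\ra .
\]
Its first part is $O_\prec(N^{C\tau}B^\theta Y/\zeta)$ by \eqref{op2}. By \eqref{nash}, the second part, summed over $a$, is at most a constant times
\[
\Big(1+\frac1{\zeta\log N}\Big)\|\Upsilon S\|_2^2+\zeta\log N\,\|\Upsilon\|^2\,\Tr S^4\Theta_\zeta^2 .
\]
Since $\Tr S^4\Theta_\zeta^2\le NY$, the first bound in \eqref{HS} follows from \eqref{op2} and Gronwall's inequality.

For the second bound, apply Lemma \ref{eff} to $F=\|X_a\|_S^2$, which is $O(B^2)$ at $t=0$. By \eqref{b2}, $\|G_1\cS[X_a]G_2\|_S\prec\sqrt{BY}/\zeta$. Hence $\frac{\dd}{\dd t}\E F\prec\sqrt B\,Y/\zeta$, and we integrate.

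\subsection{Proof of \eqref{Q}}
Let $Q_0:=\Tr S\Upsilon$ and $Q:=\partial_{m_1}\partial_{m_2}Q_0$. We apply \eqref{gen} to $|Q|^2$.

First consider the expression inside the expectation in \eqref{gen} for $F=Q_0$. Recall that $\Tr ST=\sum_{x,y}s_{xy}(G_1)_{xy}(G_2)_{yx}$. The term $DF[GA]$ is $O_\prec(NB^{3/2})$ by \eqref{b1} and \eqref{K}. The terms containing $A\xi$ are $O_\prec(\sqrt B\,NY)$ by \eqref{noise}. The remaining terms equal
\[
\Tr(STST)-\Tr(S\Theta S\Theta)+\gamma\sum_{x,p,q}s_{pq}(G_1)_{xp}(G_2)_{qx}(X_x)_{qp}.
\]
By Cauchy--Schwarz, this is bounded by
\[
\|\Upsilon S\|_2\big(\|TS\|_2+\|\Theta S\|_2\big)+O_\prec(\sqrt Y)\sum_x\|X_x\|_S ,
\]
and $\|TS\|_2+\|\Theta S\|_2\prec\sqrt{NY}$. By \eqref{HS}, the whole expression has $L^2$ norm $O_\prec(N^{C\tau}B^\theta NY)$. The corresponding expression for $Q$ costs a further factor $\zeta^{-2}$.

It remains to consider the terms in which $Q$ and $\bar Q$ are each differentiated once. When the variation of $G_1$ is $G_1\xi G_1$ or $G_1A_1\xi G_1$, the variation of $Q$ is
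\[
\partial_{m_1}\Tr(\xi MG_1)\quad\text{or}\quad\partial_{m_1}\Tr(\xi MG_1A_1),\qquad M:=G_1(S\circ\partial_{m_2}G_2).
\]
The variations of $G_2$ are symmetric. By \eqref{b2} and \eqref{deriv},
\[
\|M\|_2^2\prec\frac B\zeta\|\partial_{m_2}G_2\|_S^2\prec\frac{BNY}{\zeta^2}.
\]
Since $\|G_1P_x^{1/2}\|^2+\|G_1A_1P_x^{1/2}\|_2^2\prec B/\zeta$, we get $\|MG_1\|_S^2+\|MG_1A_1\|_S^2\prec B^2NY/\zeta^3$. Taking $\partial_{m_1}$ into account, we arrive at
\[
\frac{\dd}{\dd t}\E|Q|^2\prec N^{C\tau}B^\theta\frac{NY}{\zeta^2}\big(\E|Q|^2\big)^{1/2}+\frac{B^2NY}{\zeta^5}.
\]
At $t=0$ we have $Q=0$. Hence $(\E|Q|^2)^{1/2}\prec N^{C\tau}B^\theta NY/\zeta+B\sqrt{NY}/\zeta^2$. By \eqref{Bprop}, $NY\zeta^2\ge1$, so the second term is at most $BNY/\zeta$. This completes the proof of Lemma \ref{twopoint}. \qed

\section{Proof of Theorem \ref{locallaw}}\label{sec:ll}

By Brownian scaling and complex conjugation we may assume $|m|=1$ and $\Im m>0$. Then $\zeta=1-t$, $t\le t_*:=1-\eta_*$, $T_{xy}=|G_{xy}|^2$ and $\Theta=\Theta_\zeta$. Set
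\[
\cL:=1-S,\qquad D:=\Theta^{-1}=\zeta+t\cL,\qquad\nu:=\frac1{2\ii\Im m},\qquad\cI:=\nu(G-G^*)=\zeta GG^*,
\]
and let $R$ be the diagonal part of $\cI$. The $x$-th row and the $x$-th column of $T$ both sum to $R_{xx}/\zeta$. We measure the error in $T$ by
\begin{equation}\label{E}
\cE:=DTD-RD-DR+\zeta R+t\cL=D(TD-R)-t(R-1)\cL .
\end{equation}
This matrix vanishes at $t=0$ and annihilates constant vectors on both sides. Put
\[
\Gamma=\Gamma_t:=\zeta\,\Theta_\zeta\Theta_{\eta_*},\qquad n(u)^2:=\la u,\Gamma^{-1}u\ra,\qquad\varepsilon:=\|\Gamma^{1/2}\cE\,\Gamma^{1/2}\| .
\]
By the spectral theorem for $S$, the matrix $\Gamma_t$ decreases in $t$, and
\begin{equation}\label{Gam}
\Gamma\le\Theta_{\eta_*},\qquad\cL\le2\Gamma^{-1},\qquad t^2\cL^2\Gamma\le\zeta,\qquad\Theta\Gamma^{-1}\Theta\le2/\zeta,\qquad D\Gamma D\le\zeta+\zeta^2\Theta_{\eta_*}.
\end{equation}
By \eqref{nash}, also $\Gamma_{xx}\le3$.

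Let $\vartheta:=N^\epsilon\sqrt B$, where $\epsilon>0$ is so small that $N^{6\epsilon}B\le1$. Stop the process at the first time that one of the inequalities
\begin{equation}\label{stop}
\|\Gc\|_{\sup}<\vartheta,\qquad\Lambda<\vartheta^2,\qquad\varepsilon<\sqrt\vartheta
\end{equation}
fails. All estimates below refer to the stopped process, so Lemma \ref{basic} applies. We shall improve each bound in \eqref{stop}. Transposing $H_t$ preserves its law and the stopping time, and it transposes $T$ and $\cE$. We refer to this as \emph{symmetry}.

\subsection{Commutator bounds}
For a real vector $u$ with $n(u)\le1$, define the vectors $h_u:=t\cL u$ and $f_u:=Du$, and the matrices
\[
\dot u:=Gu-uG,\qquad X_u:=Gf_uG^*,\qquad\Delta_u:=X_u-\nu(Gu-uG^*),\qquad\Omega_u:=(Gh_u+\zeta\dot u)(\zeta G^*-\nu).
\]
Using $\cI=\zeta GG^*$, one checks that
\begin{equation}\label{Delta}
\Delta_u=(Gh_u+\zeta\dot u)G^*-\nu\dot u,\qquad\Omega_u=\zeta\Delta_u-\nu Gh_u,\qquad\Omega_uG=-\nu(X_u-u\cI).
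\end{equation}
Let $r_u:=\diag\Delta_u=(TD-R)u$. We claim that
\begin{equation}\label{comm}
\|\dot u\|_2+\|\Delta_u\|_2\lesssim\frac1\zeta,\qquad\|\Omega_u\|_2\lesssim1,\qquad\|\Delta_u\|_S\lesssim\frac\vartheta{\sqrt\zeta},\qquad\|r_u\|_2\lesssim\frac{\varepsilon+\vartheta}{\sqrt\zeta}.
\end{equation}

By \eqref{Gam}, the vector $h=h_u$ satisfies $\|h\|_2^2\le\zeta$, and so $\|Gh\|_2\lesssim1$. We have $\|\dot u\|_2^2=\sum_{x,y}T_{xy}(u_x-u_y)^2$. Expanding \eqref{E} gives
\[
\la u,\cE u\ra=\la h,Th\ra+\zeta\sum_{x,y}T_{xy}(h_x-h_y)(u_y-u_x)-\frac{\zeta^2}2\|\dot u\|_2^2+t\la u,\cL u\ra .
\]
Hence $\zeta^2\|\dot u\|_2^2\lesssim1+\zeta\|\dot u\|_2$, that is, $\|\dot u\|_2\lesssim1/\zeta$. Also $\|\dot u\|_S^2\lesssim\vartheta^2\la u,\cL u\ra\lesssim\vartheta^2$. The bounds on $\Delta_u$ and $\Omega_u$ now follow from \eqref{Delta} and \eqref{b2}. By \eqref{E}, $r_u=\Theta(\cE u+(R-1)h_u)$, and \eqref{Gam} gives the last bound in \eqref{comm}.

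Since $(T-\Theta)w=r_{\Theta w}+(R-1)\Theta w$ and $n(\Theta w)^2\le2\|w\|_2^2/\zeta$, we also obtain
\begin{equation}\label{TT}
\|T-\Theta\|\lesssim(\varepsilon+\vartheta)/\zeta .
\end{equation}
By symmetry, the bounds in \eqref{comm} hold as well for
\[
\Delta_v':=X_v'-\nu(vG-G^*v),\qquad r_v':=\diag\Delta'_v=(T^TD-R)v,\qquad\text{where }X_v':=G^*f_vG .
\]

\subsection{The evolution of $\cE$}
Let $u,v$ be fixed real vectors with $n(u),n(v)\le1$ at the time under consideration. If $G$ varies by $GMG$, then to first order $\la v,\cE u\ra$ varies by $2\Re\Tr M\cY$, where
\[
\cY:=G\big[f_uG^*f_v-\nu(uf_v+vh_u)\big]G .
\]
By \eqref{Delta}, $\cY=\Delta_uh_vG+\Omega_uvG-\nu uX_v'$. Writing $vG=Gv-\dot v$ and using \eqref{Delta} again, we get
\begin{equation}\label{Ysplit}
\cY=\cY_0-\nu Z,\qquad\cY_0:=\Delta_uh_vG-\Omega_u\dot v,\qquad Z:=uX_v'+X_uv-u\cI v .
\end{equation}

\emph{The drift.} The explicit time derivative of $\la v,\cE u\ra$ is $-\la Sv,r_u\ra-\la r_v',Su\ra-\la v,Ru\ra+\la v,\cL u\ra$. Moreover, $\Tr Z=\la v,r_u\ra+\la r_v',u\ra+\la v,Ru\ra$ and $2\Re(\nu m)=1$. By \eqref{ito}, the drift of $\la v,\cE u\ra$ therefore equals
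\begin{equation}\label{drift}
2\Re\Tr\Xi\cY_0+\big[\la v,\cL u\ra+\la\cL v,r_u\ra+\la r_v',\cL u\ra\big]+\E_\xi\big[\Tr\xi X_u\xi X_v'-2\Re(\nu\Tr\xi G\xi Z)\big].
\end{equation}
By \eqref{comm}, the trace norm of $\cY_0$ is $O(1/\zeta)$. So the first term is $O(\vartheta/\zeta)$.

For the last term, write $\xi=\sum_e\xi_e$ as a sum of independent pieces indexed by the unordered pairs $e=\{x,y\}$. The contribution of $e$ involves only the restrictions of the matrices to $e\times e$, and we work with these restrictions. Write $u=\bar u+\check u$, where $\bar u=(u_x+u_y)/2$, and similarly for $v$. Put
\[
a:=X_u-\bar u\cI=\Delta_u+\nu(G\check u-\check uG^*),\qquad b:=X_v'-\bar v\cI=\Delta'_v+\nu(\check vG-G^*\check v).
\]
Then
\begin{equation}\label{Ze}
Z=(\bar u\bar v\cI+\bar ub+\bar va)+\check Z,\qquad\check Z:=\check ub+a\check v-\check u\cI\check v ,
\end{equation}
and the matrix in parentheses is Hermitian. For Hermitian $M$ we have $2\Re(\nu\Tr\xi_eG\xi_eM)=\Tr\xi_e\cI\xi_eM$. Hence all terms with $\bar u$ or $\bar v$ cancel, and the contribution of $e$ is
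\begin{equation}\label{edge}
\E_\xi\big[\Tr\xi_ea\xi_eb-2\Re(\nu\Tr\xi_eG\xi_e\check Z)\big].
\end{equation}

Now $G=m+O(\vartheta)$ and $\cI=1+O(\vartheta)$. Also $a=\check u+r_u+a'$, where $\|a'\|\lesssim\vartheta\|\check u\|+|(\Delta_u)_{xy}|$, and similarly $b=\check v+r_v'+b'$. By \eqref{Gam} and \eqref{comm},
\[
\sum_es_{xy}\|a'\|^2\lesssim\vartheta^2/\zeta,\qquad\sum_es_{xy}(\|\check u\|^2+\|a\|^2)\lesssim1/\zeta ,
\]
and the same holds for $b'$, $\check v$ and $b$. By Cauchy--Schwarz, replacing $(G,\cI,a,b)$ by $(m,1,\check u+r_u,\check v+r_v')$ changes the sum of \eqref{edge} over $e$ by $O(\vartheta/\zeta)$. Write $\nabla u=u_x-u_y$. After this replacement, \eqref{edge} equals, for $x\ne y$,
\[
s_{xy}\big[-\nabla u\nabla v-\nabla v\nabla r_u-\nabla u\nabla r_v'+r_u(x)r_v'(y)+r_u(y)r_v'(x)\big].
\]
For $x=y$ it equals $(1+\gamma)s_{xx}r_u(x)r_v'(x)$. Summed over $e$, the three gradient terms cancel the middle bracket in \eqref{drift} exactly. The rest is $O(\|r_u\|_2\|r_v'\|_2)=O(\vartheta/\zeta)$ by \eqref{stop}. Thus the drift is $O(\vartheta/\zeta)$.

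\emph{The martingale.} The martingale part of $\dd\la v,\cE u\ra$ is $-2\Re\Tr(\cY\,\dd H_t)$. By \eqref{Ysplit}, the rate of its quadratic variation is at most $C(\|\cY_0\|_S^2+\|Z-Z^*\|_S^2)$. We sum this over any family of vectors $v$ with $\sum_vvv^T\le\Gamma$. For such a family, $\sum_vv_x^2\le3$ and $\sum_vh_vh_v^T\le\zeta$. By \eqref{b1}, \eqref{b2} and \eqref{comm},
\begin{align*}
\sum_v\|\Delta_uh_vG\|_S^2&\le\zeta\sum_{x,y,p}s_{xy}|(\Delta_u)_{xp}|^2|G_{py}|^2\lesssim\zeta\vartheta^2\|\Delta_u\|_2^2\lesssim\vartheta^2/\zeta,\\
\sum_v\|\Omega_u\dot v\|_S^2&\lesssim\sum_v\big(\|\Omega_uGv\|_S^2+\|\Omega_uvG\|_S^2\big)\lesssim\vartheta^2\|\Omega_u\|_2^2/\zeta\lesssim\vartheta^2/\zeta .
\end{align*}
The diagonal of $Z-Z^*$ vanishes. For $x\ne y$, \eqref{Ze} gives
\[
|(Z-Z^*)_{xy}|\lesssim\|\check u\|\,|b_{xy}|+\|\check v\|\,|a_{xy}|+\vartheta\|\check u\|\|\check v\| .
\]
Put $w_p:=\overline{G_{px}}G_{py}$, so that $\|w\|_2^2\lesssim\vartheta^2/\zeta$ and $\|w\|_1\lesssim1/\zeta$. By \eqref{Gam} and \eqref{nash},
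\[
\sum_v|(X_v')_{xy}|^2\le\la w,D\Gamma Dw\ra\le3\zeta\|w\|_2^2+\zeta^2B\|w\|_1^2\lesssim\vartheta^2 .
\]
Hence $\sum_v|b_{xy}|^2\lesssim\vartheta^2$, and $\sum_v\|Z-Z^*\|_S^2\lesssim\vartheta^2\la u,\cL u\ra+\|\Delta_u\|_S^2\lesssim\vartheta^2/\zeta$. The summed rate is therefore $O(\vartheta^2/\zeta)$. By symmetry, the same holds when $v$ is fixed and $u$ is summed.

Let $t_k:=\min(1-2^{-k},t_*)$. For $t\le t_k$ we have $\Gamma_{t_k}\le\Gamma_t$. The bounds just proved therefore control the drift and both quadratic variations of $\Gamma_{t_k}^{1/2}\cE_t\Gamma_{t_k}^{1/2}$. By \eqref{freedman}, the norm of this matrix is $O_\prec(\vartheta)$ for all $t\le t_k$. Since $\Gamma_t\le4\Gamma_{t_k}$ for $t_{k-1}\le t\le t_k$, we conclude with \eqref{TT} that
\begin{equation}\label{epsbound}
\varepsilon\prec\vartheta,\qquad\|T-\Theta\|\prec\vartheta/\zeta .
\end{equation}

\subsection{Closing the bootstrap}
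Let $X_a:=GP_aG^*$, $g_a:=Ts_a$ and $g_a':=T^Ts_a$. By \eqref{b1}, the entries of $g_a$ are $O(\vartheta^2)$ and $\|g_a\|_1\lesssim1/\zeta$. Since $X_a\ge0$,
\[
\|X_a\|_S\le\|g_a\|_2\lesssim\vartheta/\sqrt\zeta,\qquad\|X_a\|_2\lesssim\vartheta/\zeta .
\]
We have $\|S^2\Theta g_a\|_2^2\le\zeta^{-1}\la g_a,S^2\Theta g_a\ra\lesssim B/\zeta^3$. With \eqref{epsbound}, this gives
\[
\|TSg_a\|_2\le2\|g_a\|_2+O_\prec(\sqrt B\,\zeta^{-3/2}).
\]
In \eqref{vec}, the remainder is $O(\vartheta^2\zeta^{-3/2})$ and the martingale is $O_\prec(\vartheta^2\zeta^{-1/2})$. As $\vartheta^2\le\sqrt B$, Gronwall's inequality and symmetry give
\begin{equation}\label{ga}
\|g_a\|_2+\|g_a'\|_2\prec\sqrt{B/\zeta}.
\end{equation}

Next consider $(STS)_{ab}=\Tr P_aGP_bG^*$, which is at most $B$ at $t=0$. Let $M:=GP_bG^*P_aG$. By \eqref{b1} and $\Lambda\le\vartheta^2$, the trace norm of $M$ is $O(\vartheta^2/\zeta)$, and $|M_{xy}|^2\le\vartheta^4g_b(x)g_a'(y)$. The drift of $(STS)_{ab}$ is
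\[
2\Re\Tr\Xi M+\Tr\big(G^*P_aG\,\Sigma[X_b]\big)=O\big(\vartheta^3/\zeta+\|g_a'\|_2\|g_b\|_2\big).
\]
The rate of its quadratic variation is $O(\vartheta^4\|g_a'\|_2\|g_b\|_2)$. By \eqref{ga} and $\vartheta^3\le B$,
\begin{equation}\label{STS}
\|STS\|_{\sup}\prec B .
\end{equation}

We pass to the entries of $G$ by the standard Schur complement argument \cite{EKYY}. Let $\psi:=\|\Gc\|_{\sup}$. Upper indices denote removed rows and columns. Under \eqref{stop}, the entries of $G^{(x)}$ and $G^{(xy)}$ differ from those of $G$ by $O(\psi^2)$. Writing $H$ for $H_t$, we have, for $x\ne y$,
\[
G_{xy}=-G_{xx}G^{(x)}_{yy}\Big(H_{xy}-\sum_{p,q\notin\{x,y\}}H_{xp}G^{(xy)}_{pq}H_{qy}\Big),\qquad\frac1{G_{xx}}=H_{xx}-z_t-\sum_{p,q\ne x}H_{xp}G^{(x)}_{pq}H_{qx}.
\]
Conditionally on the minor, a Gaussian linear, bilinear or quadratic form deviates from its mean by $O_\prec$ of its standard deviation. We apply this to the unstopped process on a fine polynomial grid of times, and extend it to all times by continuity. With \eqref{STS} we obtain
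\[
|G_{xy}|\prec\sqrt B+\psi^2\quad(x\ne y),\qquad\big|\big((1-tm^2S)\diag\Gc\big)_x\big|\prec\sqrt B+\psi^2 .
\]
By \eqref{stab} and $\psi^2\le\vartheta^2\le\sqrt B$, it follows that $\psi\prec\sqrt B$.

Finally, consider the matrix $P_a^{1/2}GP_b^{1/2}$, whose norm is at most $B$ at $t=0$. By \eqref{ito} and \eqref{b1}, its drift has norm $O(\vartheta^3/\zeta)$. One of its two quadratic variations has rate $P_a^{1/2}G\Sigma[X_b]G^*P_a^{1/2}$, and the other is analogous. The entries of $X_b$ are $O(B+\psi^2)$, so $\|\Sigma[X_b]\|\prec B$ and the rate is $O_\prec(B\vartheta^2/\zeta)$. By \eqref{freedman},
\[
\Lambda\prec\sqrt B\,\vartheta=N^\epsilon B .
\]

Each bound in \eqref{stop} has now been improved by a power of $N$. With probability at least $1-N^{-C}$, for any fixed $C$, the process is therefore not stopped before $t_*$. As $\epsilon$ is arbitrary, this proves the first three bounds in \eqref{ll}. For the last one, let $x\ne y$ and use $G_{xy}=-G_{xx}\sum_{p\ne x}H_{xp}G^{(x)}_{py}$ together with $G^{(x)}_{py}=G_{py}-G_{px}G_{xy}/G_{xx}$. This gives
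\[
T_{xy}\prec\sum_{p\ne x}s_{xp}|G^{(x)}_{py}|^2\prec(ST)_{xy}+B\,T_{xy},
\]
and the last term is absorbed on the left. \qed

\end{document}
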